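\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\om}{\omega}

\begin{document}

\title{\Large\bf Blowup rates for the Navier-Stokes equation in critical \\ Besov spaces up to the endpoint $\dot B^{-1}_{\infty,q}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a mild solution of the Navier-Stokes equation in $\R^d$, $d\ge3$, blows up at a finite time $T_*$. We prove that, for $d<p\le\infty$ and $q<\infty$,
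$$
\limsup_{t\to T_*}\frac{\|u(t)\|_{\dot B^{-1+d/p}_{p,q}}}{\big(\log_m\frac1{T_*-t}\big)^{c}}=\infty,
$$
where $\log_m$ is the $m$-fold logarithm. For $p<\infty$ we obtain $m=2$ in 3D and $m=3$ in higher dimensions, one logarithm fewer than in the $L^d$ rates of Tao and Palasek. The endpoint $p=\infty$, not covered by the earlier qualitative criteria, costs one more logarithm. For $d=4$ and $p,q<\infty$ we also show that the norm tends to infinity as $t\to T_*$.
\end{abstract}

\section{Introduction}

We study singularities of the incompressible Navier-Stokes equation (NS)
\begin{align}\label{ns}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla\pi=0,\qquad {\rm div}\,u=0
\end{align}
for a velocity $u$ and a pressure $\pi$ on $\R^d$, $d\ge3$. The map $u\mapsto\lambda u(\lambda x,\lambda^2t)$ sends solutions to solutions, and a norm that it preserves is called critical. With $s_p:=-1+d/p$, one has the chain of critical spaces
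$$
L^d\subset\dot B^{s_p}_{p,q}\subset\dot B^{-1}_{\infty,q}\subset\dot B^{-1}_{\infty,\infty},\qquad d<p<\infty,\quad d\le q<\infty .
$$

A divergence free field $u$ is a mild solution if
\begin{align}\label{duh}
u(t)=e^{(t-s)\Delta}u(s)-\int_s^te^{(t-t')\Delta}\mathbb P\,{\rm div}(u\otimes u)(t')\,dt',\qquad s<t,
\end{align}
where $\mathbb P$ is the Leray projection. We say that $u$ \emph{blows up at} $T_*<\infty$ if it is bounded on compact subintervals of $(0,T_*)$ but unbounded as $t\to T_*$. This is what happens at a finite maximal existence time for data in $L^\infty$, in $L^d$, or in $\dot B^{s_p}_{p,q}$ with $p,q<\infty$. A bounded mild solution has bounded derivatives of all orders away from its initial time, and at a blowup time Leray's bound holds (see \cite{KNSS}):
\begin{align}\label{leray}
\|u(t)\|_{L^\infty}\ge c(T_*-t)^{-1/2}.
\end{align}

The question is for which critical spaces $X$ blowup forces
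\begin{align}\label{crit}
\limsup_{t\to T_*}\|u(t)\|_X=\infty .
\end{align}
Escauriaza, Seregin and \v Sver\'ak \cite{ESS} proved this for $L^3(\R^3)$, and Gallagher, Koch and Planchon \cite{GKP} for $\dot B^{s_p}_{p,q}(\R^3)$ with $p,q<\infty$. Seregin \cite{Se} and Albritton \cite{Al} replaced the upper limit by a limit in these two results; see also \cite{AB}. For $d\ge4$, the space $L^d$ was treated in \cite{DD,DW}, and the spaces $\dot B^{s_p}_{p,q}$ with $p,q<\infty$ by Li and Wang \cite{LW}, whose theorem is our starting point. The corresponding limit statement for $d\ge4$ is recorded as open in \cite{Pa2}.

These proofs need $p<\infty$, because they apply backward uniqueness near spatial infinity, where a decaying solution is regular. Wang and Zhang \cite{WZ} allowed two components of a 3D solution to be merely bounded in $BMO^{-1}$, with final value in $VMO^{-1}$, but kept $p<\infty$ for the third. Seregin and Zhou \cite{SZ} showed that in 3D a bound in $\dot B^{-1}_{\infty,\infty}$ controls the scaled energies.

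Tao \cite{Tao} made \eqref{crit} quantitative: the $L^3$ norm exceeds a power of $\log\log\log\frac1{T_*-t}$ along a sequence of times. Triple exponential bounds of this kind were extended to Lorentz spaces in \cite{FHW} and to the norm $\||D|^{s_p}u\|_{L^p}$, $p<\infty$, in \cite{HNNZ}. Palasek obtained four logarithms for $L^d$ with $d\ge4$ \cite{Pa2}. He also obtained two logarithms in 3D for axisymmetric solutions and for certain weighted norms \cite{Pa1}.

Our main result proves \eqref{crit} for every critical Besov space with $q<\infty$, and removes a logarithm from the rates of \cite{Tao,Pa2}. Write $\exp_m$ and $\log_m$ for the $m$-fold iterates, and put
$$
m=m(d,p):=\begin{cases}2,& d=3,\ p<\infty,\\ 3,& d=3,\ p=\infty,\quad\text{or}\quad d\ge4,\ p<\infty,\\ 4,& d\ge4,\ p=\infty.\end{cases}
$$
The norm of a function that lies outside a space is understood to be infinite.

\begin{thm}\label{main}
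Let $3\le d<p\le\infty$ and $1\le q<\infty$. There is $c=c(d,p)>0$ such that every mild solution that blows up at $T_*$ satisfies
$$
\limsup_{t\to T_*}\frac{\|u(t)\|_{\dot B^{s_p}_{p,q}(\R^d)}}{\big(\log_m\frac1{T_*-t}\big)^c}=\infty .
$$
\end{thm}

This follows from an a priori estimate in which the summability index $q$ is needed only at the final time.

\begin{thm}\label{quant}
Let $3\le d<p\le\infty$, $M\ge2$ and $\cE=\exp_{m-1}(M^C)$, with $C=C(d,p)$ sufficiently large. Let $u$ be a bounded mild solution on $[0,T]$ with $\sup_t\|u(t)\|_{\dot B^{s_p}_{p,\infty}}\le M$. For every integer $i$ with $2/\sqrt T\le2^i\le\|u(T)\|_{L^\infty}/\cE$, there is an integer $j$ such that
\begin{align}\label{block}
2^{|j-i|}\le\cE,\qquad 2^{-j}\|\Delta_ju(T)\|_{L^\infty}\ge1/\cE .
\end{align}
Moreover, for $1\le q<\infty$,
\begin{align}\label{apriori}
\sqrt T\,\|u(T)\|_{L^\infty}\le\cE\exp\Big(\cE^q\|u(T)\|^q_{\dot B^{-1}_{\infty,q}}\Big).
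\end{align}
\end{thm}

For example, in 3D a bound $\|u\|_{L^\infty_tL^3_x}\le M$ gives $\sqrt t\,\|u(t)\|_{L^\infty}\le\exp\exp(M^C)$.

\begin{cor}\label{typeI}
Let $d\ge3$ and let $u$ blow up at $T_*$. Suppose that $\|u(t)\|_{\dot B^{-1}_{\infty,\infty}}\le M$ for $t$ near $T_*$, and take $\cE$ from Theorem~\ref{quant} with $p=\infty$. Then $u(t)$ has a distributional limit $u(T_*)$, and for $1\le q<\infty$,
$$
\liminf_{t\to T_*}\frac{\|u(t)\|_{\dot B^{-1}_{\infty,q}}}{|\log(T_*-t)|^{1/q}}\ge\frac1{2\cE},\qquad
\limsup_{j\to\infty}2^{-j}\|\Delta_ju(T_*)\|_{L^\infty}\ge\frac1\cE .
$$
In particular, a solution bounded in $BMO^{-1}$ with $u(T_*)\in VMO^{-1}$ does not blow up at $T_*$.
\end{cor}

A localized logarithmic rate for the $L^3$ norm, under a bound in $L^{3,\infty}(\R^3)$, is due to Barker and Prange \cite{BP}. In dimension four we can prove the full limit without an additional bound.

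\begin{thm}\label{four}
Let $4<p<\infty$ and $1\le q<\infty$. If a mild solution on $\R^4$ blows up at $T_*$, then $\lim_{t\to T_*}\|u(t)\|_{\dot B^{s_p}_{p,q}}=\infty$. In particular $\|u(t)\|_{L^4}\to\infty$.
\end{thm}

Theorem~\ref{main} also yields a criterion for weak solutions.

\begin{cor}\label{LH}
Let $d\ge3$ and $q<\infty$. A Leray-Hopf solution that belongs to $L^\infty(0,T;\dot B^{-1}_{\infty,q})$ is smooth on $\R^d\times(0,T]$.
\end{cor}

\begin{rem}
A finite energy solution with $|u|\le C(|x|+\sqrt{T_*-t})^{-1}$ is bounded in $\dot B^{-1}_{\infty,\infty}$, and its $\dot B^{-1}_{\infty,q}$ norm is $O(|\log(T_*-t)|^{1/q})$. A singularity of this kind would show that the condition $q<\infty$ and the exponent $1/q$ are sharp. (A discretely self-similar singularity has been announced by Alp\"oge and Buckmaster, see \cite{NGS}. We do not use it.) Outside the setting of Corollary~\ref{typeI}, we do not obtain the full limit when $d\ge5$ or $p=\infty$. We do not know whether the values of $m$ are optimal.
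\end{rem}

As in \cite{Tao,BP}, we use Carleman inequalities to find a trace of the singularity in $u(T)$ at each scale, and then sum over the scales. The difference is that we do not surround the concentration by an annulus of regularity. We place a single regular ball of large radius $R$ beside it, at a distance $D$. If the final vorticity were negligible in the ball, the earlier vorticity at depth $D$ would be at most about $e^{-cRD}$. Unique continuation gives a lower bound of about $e^{-\Theta D^2}$, where $\Theta$ depends only on $M$. The two bounds are incompatible when $R\gg\Theta D$. A suitable ball can be found without any decay at infinity.

We write $z=(x,t)$, $B(x_0,r)$ for open balls, and
$$
Q(z_0,r)=B(x_0,r)\times(t_0-r^2,t_0),\qquad \cC(z_0,\rho,h)=\overline{B(x_0,\rho)}\times[t_0-h,t_0+h].
$$
The centre of $B$ or $Q$ is omitted when it is the origin. The vorticity is the matrix $\om_{ij}=\partial_iu_j-\partial_ju_i$, and $L=\partial_t-\Delta$. Constants $C,c>0$ depend on $d$, and on $p$ where it occurs. Since $M\ge2$, they can be absorbed into powers of $M$.

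Section~\ref{prel} contains the energy bounds, and Section~\ref{eps} an $\epsilon$-regularity criterion with polynomial constants. The two estimates for the vorticity are proved in Section~\ref{carl}. Section~\ref{mild} gives the results on mild solutions, and Section~\ref{weak} proves Corollary~\ref{LH}.

\section{Preliminary estimates}\label{prel}

Let $\Delta_j$ be the homogeneous Littlewood-Paley projections. For $s<0$, the space $\dot B^s_{p,q}$ consists of the tempered distributions $f=\sum_j\Delta_jf$ for which $\|(2^{js}\|\Delta_jf\|_{L^p})_j\|_{\ell^q}$ is finite. Set $\beta_j(f)=2^{-j}\|\Delta_jf\|_{L^\infty}$. For a Schwartz function $\psi$, let $\psi_\ell=\ell^{-d}\psi(\cdot/\ell)$. Summing the bound $\|\psi_\ell*\Delta_jf\|_{L^p}\le C_\psi(1+2^j\ell)^{-2}\|\Delta_jf\|_{L^p}$ gives, for $d<p\le\infty$,
\begin{align}\label{moll}
\|\psi_\ell*f\|_{L^p}\le C\ell^{s_p}\|f\|_{\dot B^{s_p}_{p,\infty}},\qquad
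\ell\|\psi_\ell*f\|_{L^\infty}\le C\sum_j\min\{2^j\ell,(2^j\ell)^{-1}\}\beta_j(f).
\end{align}

\begin{defn}
Fix $M\ge2$. A mild solution is \emph{admissible} on a compact interval $I$ if it is bounded on $\R^d\times I$ together with all its derivatives, and $\sqrt s\,\|e^{s\Delta}u(t)\|_{L^\infty}\le M$ for all $s>0$ and $t\in I$.
\end{defn}

The last condition is invariant under scaling and is equivalent to a bound in $\dot B^{-1}_{\infty,\infty}$. Fix a radial $0\le\eta\in C_0^\infty(B(1))$ with integral one. Inequality \eqref{L4} below is a version of the local interpolation inequality of \cite{LW,SZ}.

\begin{lem}
At each time, an admissible solution satisfies $\|\eta_\ell*u\|_{L^\infty}\le CM/\ell$ and
\begin{gather}
|u-\eta_\ell*u|(x)\le C\int_{B(x,\ell)}|x-y|^{1-d}|\om(y)|\,dy,\label{BS}\\
\int_{B(r)}|u|^4\le CM^2\int_{B(2r)}|\nabla u|^2+CM^2r^{-2}\int_{B(r)}|u|^2.\label{L4}
\end{gather}
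Inequality \eqref{BS} also holds with $\nabla u,\nabla\om$ in place of $u,\om$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{moll}. Let $G$ be the fundamental solution of $\Delta$. By the mean value property, $G-\eta_\ell*G$ vanishes outside $B(\ell)$, and its gradient is $O(|x|^{1-d})$. Convolving it with $\Delta u_j=\partial_i\om_{ij}$ gives \eqref{BS}.

For \eqref{L4} we use Hedberg's argument. Let $g$ be the maximal function of $1_{B(2r)}|\om|$. For $x\in B(r)$ and $\ell\le r$, \eqref{BS} gives $|u(x)|\le C'M/\ell+C\ell g(x)$. If $|u(x)|\ge2C'M/r$, the choice $\ell=2C'M/|u(x)|$ yields $|u(x)|^2\le CMg(x)$. Otherwise $|u(x)|^2\le CM|u(x)|/r$. Now square and integrate.
\end{proof}

With $[\pi]_r$ denoting the mean over $B(r)$, put
\begin{gather*}
E(r)=r^{2-d}\Big(\sup_{-r^2<t<0}\int_{B(r)}|u|^2+\int_{Q(r)}|\nabla u|^2\Big),\\
F(r)=r^{1-d}\int_{Q(r)}|u|^3,\qquad P(r)=r^{1-d}\int_{Q(r)}|\pi-[\pi]_r|^{3/2}.
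\end{gather*}
The next result is the bound of \cite{SZ}, in any dimension and with explicit dependence on $M$.

\begin{prop}\label{energy}
If $u$ is admissible on $[-2r^2,0]$, then
$$
r^{2-d}\int_{Q(r)}\big(|\nabla u|^2+|u|^4\big)+P(r)\le CM^8 .
$$
\end{prop}

\begin{proof}
Take $r=1$. For $1\le s\le2$, let $X(s)$ and $Y(s)$ be the suprema over $x$ of the integrals of $|\nabla u|^2$ and $|u|^4$ over $B(x,1)\times(-s,0)$. They are finite, and \eqref{L4} with Young's inequality gives $Y\le CM^2X+CM^4$.

Let $\mathcal R_i$ be the Riesz transforms. On $B(x,2)$, up to a function of time, $\pi$ differs from $\mathcal R_i\mathcal R_j(1_{B(x,4)}u_iu_j)$ by at most $C\int_{|y-x|>4}|y-x|^{-d-1}|u|^2dy$. With this normalization, its norm in $L^2(B(x,2)\times(-s,0))$ is at most $CY(s)^{1/2}$. For $1\le s<s'\le2$, the local energy identity therefore gives
$$
X(s)\le\frac{CY(s')^{1/2}}{s'-s}+CY(s')^{3/4}\le\frac12X(s')+\frac{CM^6}{(s'-s)^4}.
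$$
Iterating along $s_k=2-(9/10)^k$, we get $X(1)\le CM^6$. The bounds for $Y(1)$ and $P(1)$ follow.
\end{proof}

We shall use two classical interior estimates. First, if a vector function satisfies $|Lw|\le N^2|w|+N|\nabla w|$ on $Q(z,1/N)$, then
\begin{align}\label{LE}
|w(z)|^2+N^{-2}|\nabla w(z)|^2\le CN^{d+2}\int_{Q(z,1/N)}|w|^2 .
\end{align}
Second, for a weak solution of NS, Serrin's estimate \cite{Serrin} states that
\begin{align}\label{serrin}
|u|\le N\text{ on }Q(z,1/N)\quad\Longrightarrow\quad|\nabla^ku(z)|\le C_kN^{k+1},\quad|\partial_t\om(z)|\le CN^4 .
\end{align}
This holds in every dimension and does not involve the pressure. Indeed, $L\om$ is a combination of second derivatives of $u\otimes u$, so $\om$ is locally bounded in every Lebesgue space with finite exponent. One then bootstraps with $L\om_{ij}=\partial_j(u_k\om_{ki})-\partial_i(u_k\om_{kj})$ and $\Delta u_j=\partial_i\om_{ij}$. Finally, we recall that
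\begin{align}\label{vort}
|L\om|\le|u||\nabla\om|+2|\nabla u||\om| .
\end{align}

\section{$\epsilon$-regularity criterion}\label{eps}

We need a form of the criterion of \cite{LW} whose constants are powers of $M$. The proof is an iteration in the manner of \cite{CKN}.

\begin{prop}\label{epsreg}
There is $a=a(d)\ge1$ with the following property. If $u$ is admissible on $[t_0-2r^2,t_0]$ and
$$
\min\Big\{r^{-d-1}\int_{Q(z_0,r)}|u|,\ \ r^{-d}\int_{Q(z_0,r)}|\om|\Big\}\le M^{-a},
$$
then $|u(z_0)|\le M^a/r$.
\end{prop}

\begin{proof}
Take $z_0=0$ and $r=1$.

{\it Step 1. Decay.} For $\rho\le1$ and $\theta\le1/8$ we have
\begin{align}
E(\theta\rho)&\le C\theta^2\rho^{-d}\int_{Q(\rho/2)}|u|^2+C\theta^{1-d}\big(F(\rho/2)+P(\rho)\big),\label{itE}\\
P(\theta\rho)&\le C\theta^{5/2}P(\rho)+C\theta^{1-d}F(\rho/2).\label{itP}
\end{align}
For \eqref{itE}, test the local energy identity with the backward heat kernel with pole $(0,\theta^2\rho^2)$, cut off to $Q(\rho/2)$. For \eqref{itP}, split $\pi$ into $\mathcal R_i\mathcal R_j(1_{B(\rho/2)}u_iu_j)$ and a function harmonic in $B(\rho/2)$, and apply the gradient estimate to the latter.

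If $E(\rho)\le1$, then also
\begin{align}\label{itF}
F(\rho/2)\le CME(\rho)^{1+1/d}.
\end{align}
For $d=3$ this follows from $F(\rho)\le CE(\rho)^{3/2}$. For $d\ge4$, scale to $\rho=1$ and interpolate between $\int_{Q(1)}|u|^{2+4/d}\le CE^{1+2/d}$ and $\int_{Q(1/2)}|u|^4\le CM^2E$. The first integral has weight $d/(2d-4)\ge1/2$, which gives \eqref{itF}.

Set $\Phi=E+\theta_0^{-d-1}P$, where $\theta_0=\theta_0(d)$ is small. If $\Phi(\rho)\le c_0M^{-d}$ with $c_0=c_0(d)$ small, then
$$
\Phi(\theta_0\rho)\le C\theta_0^2\Phi(\rho)+C\theta_0^{-2d}M\Phi(\rho)^{1+1/d}\le\theta_0^{3/2}\Phi(\rho).
$$
Hence $\Phi(\rho_0)\le c_0M^{-d}$ implies $E(\rho)\le C(\rho/\rho_0)^{3/2}$ for all $\rho\le\rho_0$.

{\it Step 2. The initial scale.} Let $\rho_1\le1/2$ satisfy $\rho_1^{d+2}\ge M^{-a}$. Either alternative in the hypothesis gives $\int_{Q(\rho_1)}|u|\le CM\rho_1^{d+2}$; for the second, use \eqref{BS} with $\ell=1/2$. Interpolation with the $L^4$ bound of Proposition~\ref{energy} yields $F(\rho_1)\le CM^6\rho_1^{1/3}$. By \eqref{itP},
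$$
F(\theta\rho_1)+P(\theta\rho_1)\le CM^8\big(\theta^{5/2}+\theta^{1-d}\rho_1^{1/3}\big)=:\delta .
$$
Another use of \eqref{itE} and \eqref{itP} gives $\Phi(\rho_0)\le C(\delta^{2/3}+\delta)$ for $\rho_0=\theta\rho_1/8$. Choose $\theta$, and then $\rho_1$, as negative powers of $M$ so that $\Phi(\rho_0)\le c_0M^{-d}$. These powers do not depend on $a$, which we take large afterwards.

{\it Step 3. The pointwise bound.} By \eqref{duh} and the usual bound for the Oseen kernel,
$$
|u(0)|\le\frac M{\rho_0}+C\int_{-\rho_0^2}^0\int_{\R^d}\frac{|u|^2}{(|x|+\sqrt{|t|})^{d+1}}\,dxdt .
$$
The integral over $Q(\rho_0)$ is at most $C\rho_0^{-1}\sum_{k\ge0}2^kE(2^{-k}\rho_0)\le C/\rho_0$. The rest is at most $CM^4/\rho_0$, by Proposition~\ref{energy} on translates of $Q(\rho_0)$. Thus $|u(0)|\le M^a$ for large $a$.
\end{proof}

\begin{defn}
A point $z$ is \emph{active} if $\sum_{k=0}^3|\nabla^ku(z)|\ge\kappa:=1/100$.
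\end{defn}

\begin{lem}\label{active}
Let $b=b(d)$ be sufficiently large, $0<\sigma\le1$ and $H=(M/\sigma)^b$. If $u$ is admissible on $[t_0-2,t_0]$ and $z_0$ is active, then:
\begin{itemize}
\item[\rm(i)] for each of $f=u$ and $f=\om$, there is $y\in B(x_0,H)$ with $\int_{t_0-\sigma}^{t_0}\int_{B(y,1)}|f|\ge1/H$;
\item[\rm(ii)] $|\om|\ge1/H$ at some point of $B(x_0,H)\times[t_0-\sigma,t_0-1/H]$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that (i) fails for one choice of $f$. Proposition~\ref{epsreg} with $r=\sqrt\sigma/2$ gives $|u|\le N:=M^a/r$ on $B(x_0,H)\times[t_0-\sigma/2,t_0]$. So the bounds in \eqref{serrin} hold on $B(x_0,H-1)\times[t_0-\sigma/4,t_0]$.

Let $\delta=H^{-1/(d+3)}$. For $x\in B(x_0,H-2)$, the average of $\eta_\delta*\om(x,\cdot)$ over $(t_0-\delta,t_0)$ is at most $C\delta^{-d-2}/H=C\delta$, whichever $f$ was chosen. Hence $|\om(x,t_0)|\le CN^4\delta$. Now \eqref{BS} with $\ell=\delta^{-1/2}$ gives $|u(\cdot,t_0)|\le CN^4\delta^{1/2}$ on $B(x_0,1)$. Interpolating with $|\nabla^4u|\le CN^5$, we get $\sum_{k\le3}|\nabla^ku(z_0)|\le CN^5\delta^{1/8}$. This is less than $\kappa$ for large $b$, which proves (i).

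For (ii), use (i) with $f=\om$ and $H'=(M/\sigma)^{b'}$, and take $b$ much larger than $b'$. By Proposition~\ref{energy}, the times in $(t_0-1/H,t_0)$ contribute at most $CM^4H^{-1/2}\le1/(2H')$ to the integral. So $|\om|\ge c/H'\ge1/H$ somewhere in the remaining region.
\end{proof}

\section{Propagation of smallness for the vorticity}\label{carl}

We start from the commutator computation behind the Carleman inequalities of \cite{ESS,Tao}. Let $\varphi(x,t)$ be a quadratic polynomial in $x$, let $w$ have compact support in $x$, and put $v=e^\varphi w$. Define
\begin{gather*}
W=|\nabla\varphi|^2+\varphi_t,\qquad S=\Delta+W,\qquad \mathcal J(t)=\int\big(|\nabla v|^2-W|v|^2\big)dx,\\
Z=W_t+2\nabla\varphi\cdot\nabla W=\varphi_{tt}+4\nabla\varphi\cdot\nabla\varphi_t+4\nabla^2\varphi(\nabla\varphi,\nabla\varphi).
\end{gather*}
Then $e^\varphi Lw=(\partial_t+2\nabla\varphi\cdot\nabla+\Delta\varphi)v-Sv$. Expand the square, drop the square of the first term, and integrate the cross term by parts in $x$. At each time this gives
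\begin{align}\label{comm}
\int e^{2\varphi}|Lw|^2dx\ge \mathcal J'(t)+\int\big(|Sv|^2+4\nabla^2\varphi(\nabla v,\nabla v)+Z|v|^2\big)dx .
\end{align}

\subsection{Backward uniqueness in a large ball}

The following is a quantitative counterpart of backward uniqueness in a half space \cite{ESS}. At a fixed depth $D$, the bound improves as the radius grows.

\begin{prop}\label{BU}
Let $0<\sigma\le s\le1$ and $2\le D\le R$. Suppose that a smooth solution has no active point in $B(R+1)\times[0,s]$, and that $|\om|+|\nabla\om|\le e^{-R^2}$ on $B(R+1)\times\{s\}$. Then
$$
|\om(x,t)|\le(R/\sigma)^Ce^{-c\sigma RD}\qquad\text{for }|x|\le R-D,\quad\sigma\le t\le s .
$$
\end{prop}

\begin{proof}
Take $w=\chi(x)\om$, where $\chi\in C_0^\infty(B(R+1))$ equals one on $B(R)$ and $\|\chi\|_{C^2}\le C$. Let
$$
\varphi=g(t)(R^2-|x|^2),\qquad g(t)=(e^{2t}-1)/128 .
$$
On $[0,1]$ we have $t/64\le g\le1/16$, $g'\ge2g$ and $g''-g'\ge1/64$. Also
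$$
Z-W=(g''-g')(R^2-|x|^2)+(16gg'-4g^2-32g^3)|x|^2,
$$
and the last term is at least $4g^2|x|^2=|\nabla\varphi|^2$. Multiply \eqref{comm} by $e^{-t}$ and integrate over $[0,s]$:
$$
\iint e^{-t}\big((1-8g)|\nabla v|^2+(Z-W)|v|^2\big)\le\iint e^{-t}e^{2\varphi}|Lw|^2+|\mathcal J(0)|+|\mathcal J(s)| .
$$
Both boundary terms are $O(R^{d+2})$, the first because $g(0)=0$ and the second by hypothesis.

Let $\Omega=\{|x|^2\le R^2-1\}$. Outside $\Omega$ we have $\varphi\le1$, so all integrands are $O(R^2)$. In $\Omega$ the left integrand is at least $\frac1{64}e^{-t}e^{2\varphi}(|\om|^2+|\nabla\om|^2)$. By \eqref{vort}, the right integrand is at most $8\kappa^2e^{-t}e^{2\varphi}(|\om|^2+|\nabla\om|^2)$ there, and can be absorbed. Therefore
$$
\int_0^s\int_\Omega e^{2\varphi}|\om|^2\le CR^{d+2}.
$$
For $z$ as in the statement, $Q(z,\sqrt\sigma/2)$ lies in $\Omega\times[0,s]$, and $\varphi\ge c\sigma RD$ on it. Estimate \eqref{LE} finishes the proof.
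\end{proof}

\subsection{A barrier argument}

We next propagate smallness in space, through regions where no bound on $u$ is known beforehand. The first lemma says that a solution cannot touch a suitably convex exponential barrier.

\begin{lem}\label{touch}
There is $C_0=C_0(d)$ with the following property. Let $\xi=\nu\cdot x+Vt$, where $|\nu|=1$ and $|V|\le16$. Let $\tau,\mu,\ell,N>0$ satisfy
\begin{align}\label{param}
\tau\ge C_0(1+\mu\ell),\qquad\mu\ge C_0N^2,\qquad\mu\ell^2\ge C_0\log(\tau+\tau\ell).
\end{align}
Suppose that $w$ is smooth on the Euclidean ball $\cB(\ell)=\{|z|<\ell\}\subset\R^{d+1}$, and that there
$$
|Lw|\le N^2|w|+N|\nabla w|,\qquad|w|\le\exp\big(-\tau\xi-\mu\xi^2+\mu|z|^2/20\big).
$$
Then $|w(0)|<1$.
\end{lem}

\begin{proof}
By \eqref{param}, $\mu\le\tau^2$ and $\tau\ell\ge C_0$. Let $\varphi=\tau\xi+\mu\xi^2-\mu|z|^2/10$. On $\cB(\ell)$,
$$
\nabla\varphi=\tau\nu+O(\mu\ell),\qquad\varphi_t=O(\tau),\qquad\nabla^2\varphi=2\mu\,\nu\otimes\nu-\tfrac\mu5I .
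$$
For large $C_0$ it follows that $W\le2\tau^2$ and $Z\ge7\mu\tau^2$. For $v\in C_0^\infty(\cB(\ell))$, with space-time $L^2$ norms,
$$
2\mu\|\nabla v\|^2=2\mu\iint\big(W|v|^2-v\cdot Sv\big)\le5\mu\tau^2\|v\|^2+\|Sv\|^2 .
$$
So the time integral of the right side of \eqref{comm} is at least $\mu\|\nabla v\|^2+2\mu\tau^2\|v\|^2$. Consequently
\begin{align}\label{carl2}
\mu\iint e^{2\varphi}\big(\tau^2|f|^2+|\nabla f|^2\big)\le C\iint e^{2\varphi}|Lf|^2,\qquad f\in C_0^\infty(\cB(\ell)).
\end{align}

Take $f=\chi w$, with a standard cutoff $\chi$ equal to one on $\cB(\ell/2)$ and supported in $\cB(3\ell/4)$. The terms $N^2|f|+N|\nabla f|$ in the bound for $|Lf|$ are absorbed by the left side of \eqref{carl2}. The other terms are supported in $\ell/2\le|z|\le3\ell/4$ and are at most $C(\tau^2|w|+\tau|\nabla w|)$.

Now $e^\varphi|w|\le e^{-\mu|z|^2/20}$, and $\varphi$ has bounded oscillation on cylinders $Q(z,1/\tau)$. By \eqref{LE} on these cylinders, those other terms are at most $C\tau^2e^{-\varphi}e^{-c\mu\ell^2}$. Using \eqref{LE} at the origin, and then \eqref{carl2}, we obtain
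$$
|w(0)|^2\le C\tau^{d+4}\mu^{-1}\ell^{d+1}e^{-c\mu\ell^2}\le C\tau(\tau\ell)^{d+3}e^{-c\mu\ell^2}<1 .\qedhere
$$
\end{proof}

\begin{lem}\label{sweep}
There is $C_1=C_1(d)$ with the following property. Let $D\ge100$ and $\tau\ge C_1M^2$. Let $u$ be admissible on $[-D,D]$, with $|\om|\le e^{-C_1\tau D}$ on $\cC(0,D,D)$. Assume that at every $(x,t)\in\cC(0,6D,4D/5)$:
\begin{itemize}
\item[$(*)$] if $|\om|\le e^{-\tau}$ on $B(x',1)\times[t-1,t]$ for some $x'$ with $|x'-x|\le20$, then $|\om(x,t)|\le1$.
\end{itemize}
Then $|\om|\le e^{-\tau D}$ on $\cC(0,2D,D/2)$.
\end{lem}

\begin{proof}
{\it Step 1. The barriers.} Let $K=2560$, and define $\Psi$ on $[-1,5D]$ by
$$
\Psi(0)=0,\qquad\Psi'(0)=1,\qquad\Psi''/\Psi'=\gamma(y):=K/D+(2+y)^{-3/2}.
$$
For $y\ge0$ we have $1\le\Psi'\le e^{5K+2}$, uniformly in $D$. For $D\le\alpha\le5D$ put $y_\alpha=\alpha-|x|-8t^2/D$. The set $\{y_\alpha\ge-1\}$ lies in $\cC(0,6D,4D/5)$. Consider the statement
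\begin{align}\label{barrier}
|\om|\le e^{-\tau\Psi(y_\alpha)}\quad\text{on }\{y_\alpha\ge0\}.
\end{align}
It holds for $\alpha=D$ if $C_1\ge6e^{5K+2}$. For $\alpha=5D$ it implies the lemma. By continuity there is a largest $\alpha$ for which it holds. Suppose that this $\alpha$ is less than $5D$, and write $y=y_\alpha$.

We have $|\om|\le1$ on $\{-1\le y\le0\}$. If $|x|\le D$, this is part of the hypothesis. Otherwise apply $(*)$ with $x'=x-20x/|x|$, noting that $y\ge1$ on $B(x',1)\times[t-1,t]$.

Thus the inequality in \eqref{barrier} holds on the compact set $\{y\ge-1\}$, and it is strict where $y<0$ or $|x|\le D$. Since $\alpha$ is maximal, equality occurs at a point $z_1$ with $y_1:=y(z_1)\ge0$ and $|x_1|>D$.

{\it Step 2. Coefficients near $z_1$.} From now on $z=(x,t)$ denotes the displacement from $z_1$. Let $\ell=c_1(2+y_1)\le5c_1D$, with $c_1=c_1(d)$ small. The function $y$ is $17$-Lipschitz on $\cB(4\ell)$, so $y\ge\frac34y_1-\frac12$ there. Hence $|\om|\le e^{-y}\le C\ell^{-3}$ on $\cB(4\ell)$, and \eqref{BS} gives $|u|\le CM/\ell$ on $\cB(3\ell)$.

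Since $\ell\ge2c_1$, we can apply \eqref{serrin} and then \eqref{LE} on cylinders of radius $1/(CM)$. This gives $|\nabla\om|\le CM\ell^{-3}$ on $\cB(2\ell)$. By \eqref{moll} and the differentiated form of \eqref{BS}, $|\nabla u|\le CM\ell^{-2}$ on $\cB(\ell)$. Therefore
$$
|L\om|\le N^2|\om|+N|\nabla\om|\quad\text{on }\cB(\ell),\qquad N=CM/\ell .
$$

{\it Step 3. Contradiction.} Let $\xi$ be the linear part of $y-y_1$ at $z_1$. It has the form required in Lemma~\ref{touch}, and $|y-y_1-\xi|\le8|z|^2/D$ on $\cB(\ell)$. Put $\tau_1=\tau\Psi'(y_1)$ and $\mu=\tau_1\gamma(y_1)/8$. We have $\gamma(y_1)\ell\le c_1(5K+1)$. So for small $c_1$, $\Psi''(y)\ge\frac12\Psi''(y_1)$ on $\cB(\ell)$, and Taylor's formula gives
\begin{align*}
\tau\Psi(y)-\tau\Psi(y_1)&\ge\tau_1(y-y_1)+2\mu(y-y_1)^2\\
&\ge\tau_1\xi+\mu\xi^2-\Big(\frac{64}K+\frac{128\ell^2}{D^2}\Big)\mu|z|^2
\ge\tau_1\xi+\mu\xi^2-\frac{\mu|z|^2}{20}.
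\end{align*}
For small $c_1$ we also have $\mu\ell\le\tau_1/(2C_0)$. Moreover $\tau\le\tau_1\le C\tau$ and $\mu\ell^2\ge c\tau(2+y_1)^{1/2}$. Hence \eqref{param} holds with $\tau_1$ in place of $\tau$, once $C_1$ is large. Lemma~\ref{touch} applies to $w(z)=e^{\tau\Psi(y_1)}\om(z_1+z)$ and contradicts $|w(0)|=1$.
\end{proof}

\subsection{Unique continuation without a regularity assumption}

Let $u$ be admissible on $[t_0-h,t_0+h]$, where $0<h\le\rho^2/100$. Consider the implication
\begin{align}\label{double}
\rho^2|\om|\le e^{-\Lambda}\text{ on }\cC(z_0,\rho,h)\ \Longrightarrow\ (2\rho)^2|\om|\le e^{-c\Lambda}\text{ on }\cC(z_0,2\rho,h/2),
\end{align}
with $c=1/(2C_1)$. Rescaling about $z_0$ by $\lambda=h/\rho$ turns the first cylinder into $\cC(0,D,D)$, where $D=\rho^2/h$. Put $\tau=\Lambda/(C_1D)$. By Lemma~\ref{sweep}, \eqref{double} holds whenever $\tau\ge C_1M^2$ and the rescaled solution satisfies $(*)$. In particular, it holds if
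\begin{align}\label{regcase}
\Lambda\ge C_1^2M^2\rho^2/h\quad\text{and}\quad|\om|\le(\rho/h)^2\text{ on }\cC(z_0,6\rho,h),
\end{align}
because $(*)$ is then trivial. We now use this special case to verify $(*)$ in general. As in \cite{Tao}, we pass through regular time intervals when $d=3$. As in \cite{Pa2}, partial regularity replaces them when $d\ge4$.

\begin{prop}\label{UC}
Let $\Theta=M^C$ if $d=3$ and $\Theta=\exp(M^C)$ if $d\ge4$, with $C=C(d)$ large. If $u$ is admissible on $[t_0-h,t_0+h]$, $0<h\le\rho^2/100$ and $\Lambda\ge\Theta\rho^2/h$, then \eqref{double} holds.
\end{prop}

\begin{proof}
After rescaling and translation, it suffices to prove the following. If $u$ is admissible on $[-20,0]$, $|x'|\le20$, $\tau\ge\Theta/C_1$ and $|\om|\le e^{-\tau}$ on $B(x',1)\times[-1,0]$, then $|\om(0)|\le1$. Let $\delta$ be a negative power of $M$, to be fixed in Step 3. The constants below do not depend on $\delta$.

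{\it Step 1. The set $\mathcal Z=\{z\in B(200)\times[-1,0]:|\om(z)|>\delta^{-2}\}$ is covered by at most $M^C\delta^{2-d}$ cylinders $\cC(z_i,\delta,\delta^2)$.}

Let $z\in\mathcal Z$. By \eqref{serrin}, $|u|>1/(C\delta)$ somewhere in $Q(z,C\delta)$. Proposition~\ref{epsreg} with $r=CM^a\delta\le1$ and the Cauchy-Schwarz inequality then give
$$
\int_{Q(z,2r)}|\om|^2\ge cM^{-2a}r^{d-2}.
$$
Take a maximal $\delta$-separated family $\{z_i\}\subset\mathcal Z$ for the metric $\max(|x|,|t|^{1/2})$. The cylinders $Q(z_i,2r)$ overlap at most $M^C$ times, so Proposition~\ref{energy} gives the stated bound on their number.

{\it Step 2. We have $|\om|\le\delta$ on $Q(1/2)$ outside a set of measure at most $M^C\delta$.}

It is enough to consider $(x,t)\in Q(1/2)$ with $t\le-\delta^2$.

If $d=3$, discard the times within $2\delta^2$ of some $t_i$. They have measure at most $M^C\delta$. For any other $t$, apply \eqref{double} five times with centre $(x',t)$, taking $\rho=2^k$ and $h=2^{-k}\delta^2$ for $0\le k\le4$. Condition \eqref{regcase} holds each time if $\tau\ge CM^2\delta^{-2}$. We get $|\om(\cdot,t)|\le e^{-c\tau}\le\delta$ on $B(x',32)\supset B(1/2)$.

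If $d\ge4$, discard $(x,t)$ when, for some $i$, we have $|t-t_i|\le2\delta^2$ and the segment $[x,x+x']$ passes within $7\delta$ of $x_i$. Each $i$ removes a set of measure $O(\delta^{d+1})$, so the total is at most $M^C\delta^3$. For any other $(x,t)$, move the centre along the segment from $x+x'$ to $x$, in $O(1/\delta)$ steps of length at most $\delta$. At step $k$ apply \eqref{double} with
$$
\rho=\delta,\qquad h=2^{-k}\delta^2/100,\qquad\Lambda=(2C_1)^{-k}\tau .
$$
If $\tau\ge M^2e^{C/\delta}$, then \eqref{regcase} holds at every step, and we end with $|\om(x,t)|\le\delta$.

{\it Step 3. Conclusion.} Step 2 and Proposition~\ref{energy} give $\int_{Q(1/2)}|\om|\le M^C\delta^{1/2}$. For small $\delta$, Proposition~\ref{epsreg} yields $|u|\le4M^a$ on $Q(1/4)$. By \eqref{serrin}, $\om$ is $M^C$-Lipschitz on $Q(1/8)$. Thus $|\om(0)|>1$ would imply $\int_{Q(1/8)}|\om|\ge M^{-C}$. This is impossible once $\delta$ is a sufficiently large negative power of $M$. With this $\delta$, the conditions on $\tau$ in Step 2 hold for $\Theta$ of the stated form.
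\end{proof}

\section{Mild solutions in critical Besov spaces}\label{mild}

\subsection{A regular ball beside an active point}

\begin{lem}\label{key}
Let $u$ be admissible on $[-3,0]$, and let $0<3\sigma\le s\le1$. Let $H=(M/\sigma)^b$, $D\ge H$ and $R\ge\Theta H^3D$. Suppose that $B(R+2)\times[-s,0]$ contains no active point, while $\overline{B(R+D)}\times[-s+3\sigma,0]$ contains one. Then $\beta_j(u(0))\ge e^{-CR^2}$ for some $j$ with $|j|\le CR^2$.
\end{lem}

\begin{proof}
We claim that $|\om|+|\nabla\om|>e^{-R^2}$ at some point $(\bar x,0)$ with $|\bar x|<R+1$. If not, Proposition~\ref{BU} gives
$$
|\om|\le(R/\sigma)^Ce^{-c\sigma RD}\quad\text{on }\overline{B(R-D)}\times[-s+\sigma,0].
$$
By Lemma~\ref{active}(ii), there is a point $z'$ with
$$
|\om(z')|\ge1/H,\qquad|x'|\le R+2D,\qquad-s+2\sigma\le t'\le-1/H .
$$
Let $x_0$ be the point of $\overline{B(R-4D)}$ nearest to $x'$, and put $\rho=3D$ and $h=1/H$. The cylinder $\cC((x_0,t'),\rho,h)$ lies in the region of smallness. Since $\sigma D\ge1$ and $R$ is large, we have $\rho^2|\om|\le e^{-\Lambda}$ on it, where
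$$
\Lambda=c\sigma RD/2\ge c\Theta H^2D^2/2\ge\Theta\rho^2/h .
$$
As $|x'-x_0|\le2\rho$, Proposition~\ref{UC} gives $|\om(z')|\le e^{-c\Lambda}<1/H$. This contradiction proves the claim.

Set $\ell=e^{-R^2}/4$. Then $|\nabla^ku(\bar x,0)|\ge\ell$ for $k=1$ or $k=2$, while $|\nabla^{k+1}u(\cdot,0)|\le\kappa$ on $B(\bar x,1)$. Hence $|\nabla^k\eta_\ell*u(\bar x,0)|\ge\ell/2$, and \eqref{moll} gives
$$
\sum_j\min\{2^j\ell,(2^j\ell)^{-1}\}\beta_j(u(0))\ge c\ell^4 .
$$
The terms with $2^j\ell\notin[\ell^5,\ell^{-5}]$ contribute at most $CM\ell^5\le c\ell^4/2$. So $\beta_j(u(0))\ge c'\ell^4$ for one of the other indices.
\end{proof}

\begin{prop}\label{onescale}
Let $d,p,M,\cE$ be as in Theorem~\ref{quant}. Suppose that $u$ is admissible on $[-3,0]$, $\sup_t\|u(t)\|_{\dot B^{s_p}_{p,\infty}}\le M$ and $\|u(0)\|_{L^\infty}\ge\cE$. Then $\beta_j(u(0))\ge1/\cE$ for some $j$ with $2^{|j|}\le\cE$.
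\end{prop}

\begin{proof}
{\it Case 1: $p<\infty$.} Let $\mathcal K$ be the family of closed unit lattice cubes $I$ such that $I\times[-1,0]$ contains an active point. We first bound their number $n$.

By Lemma~\ref{active}(i) with $\sigma=1$, within distance $M^b$ of each $I\in\mathcal K$ there is a unit ball $B_I$ with $\int_{-2}^0\int_{B_I}|u|\ge M^{-b}$. By \eqref{BS} and Proposition~\ref{energy}, $\int_{-2}^0\int_{B_I}|u-\eta_\ell*u|\le CM^4\ell$ for $\ell\le1$. With $\ell=cM^{-b-4}$, it follows that
$$
\int_{-2}^0\int_{B_I}|\eta_\ell*u|^p\ge M^{-C}.
$$
The balls $B_I$ overlap at most $M^C$ times, and $\|\eta_\ell*u(t)\|_{L^p}\le M^C$ by \eqref{moll}. Hence $n\le M^C$.

For $I\in\mathcal K$, let $-s_I$ be the last time at which $I$ contains an active point. Put $\sigma=1/(3n+3)$. One of the $n+1$ intervals $(s-3\sigma,s]$, with $s=3\sigma,6\sigma,\dots,1$, contains no $s_I$. Fix this $s$, and let $U$ be the union of the cubes with $s_I\le s$. The set $U$ is compact. It is nonempty because there is an active point at time $0$. Every active point of $\R^d\times[-s,0]$ lies over $U$, and each cube of $U$ has an active point at a time in $[-s+3\sigma,0]$.

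Take $D=H=(M/\sigma)^b$ and $R=\Theta H^4$, and move the origin to a point at distance exactly $R+2$ from $U$. Lemma~\ref{key} applies with $R\le\Theta M^C$. Since $e^{CR^2}\le\exp_{m-1}(M^{C'})$, the assertion follows.

{\it Case 2: $p=\infty$.} Translate so that $|u(0,0)|\ge\cE/2$. For $0<r\le1$ let
$$
\cA(r)=\Big\{x:\ \sum_{k=0}^3r^{k+1}|\nabla^ku(x,t)|\ge\kappa\ \text{ for some }t\in[-r^2,0]\Big\}.
$$
These sets are closed and increase with $r$. They contain $0$ when $r\ge1/\cE$.

The ball $B(1)$ contains $c\rho^{-d}$ disjoint balls of radius $\rho$. By Proposition~\ref{energy}, one of them, with centre $x_*$, satisfies $\int_{Q((x_*,0),\rho)}|\om|^2\le CM^8\rho^d$. Therefore
$$
\rho^{-d}\int_{Q((x_*,0),\rho)}|\om|\le CM^4\rho .
$$
Take $\rho=cM^{-a-4}$. Proposition~\ref{epsreg} and \eqref{serrin} provide a dyadic number $r_0\in[M^{-C},1]$ such that $B(x_*,r_0)$ does not meet $\cA(r_0)$.

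Let $\sigma=1/4$, $H=(4M)^b$ and $J=\lceil8\Theta H^3/r_0\rceil$. We may assume $\cE\ge4^J/r_0$. The numbers
$$
f_i={\rm dist}\big(x_*,\cA(2^{-i}r_0)\big),\qquad0\le i\le2J,
$$
are nondecreasing and lie in $[r_0,1]$. So $f_{i+1}-f_i\le1/J$ for some $i$ with $J\le i<2J$. Rescale about $(x_*,0)$ by $r=2^{-i}r_0$, and set
$$
R=f_i/r-2,\qquad D=2H+1/(Jr).
$$
The rescaled solution has no active point in $B(R+2)\times[-1,0]$. By the definition of $f_{i+1}$, it has one in $\overline{B(R+D)}\times[-1/4,0]$. Moreover $2^J\le R+2\le4^J/r_0$ and $1/r\le2R/r_0$, so
$$
\Theta H^3D\le2\Theta H^4+R/4\le R .
$$
Lemma~\ref{key} applies with $s=1$ and $R\le\exp(\Theta M^C)$. Undoing the scaling shifts $j$ by $\log_2(1/r)\le R^2$. Again $e^{CR^2}\le\exp_{m-1}(M^{C'})$, which completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{main} and \ref{quant}}

\begin{proof}[Proof of Theorem~\ref{quant}]
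After $M$ is multiplied by a constant, the solution $2^{-i}u(2^{-i}x,T+4^{-i}t)$ satisfies the hypotheses of Proposition~\ref{onescale}. This gives \eqref{block}.

There are at least $\log_2(\sqrt T\|u(T)\|_{L^\infty}/(4\cE))$ integers $i$ in the stated range. Each $j$ serves at most $2\log_2\cE+1$ of them. At most $\cE^q\|u(T)\|^q_{\dot B^{-1}_{\infty,q}}$ indices $j$ satisfy $\beta_j(u(T))\ge1/\cE$. Comparing these numbers gives \eqref{apriori} with $\cE^2$ in place of $\cE$, and it remains to enlarge $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $c=1/(4C)$, with $C$ from Theorem~\ref{quant}. If the assertion fails, then for some $A$ and $t_0$,
$$
\|u(t)\|_{\dot B^{s_p}_{p,q}}\le M(t):=A\Big(\log_m\frac1{T_*-t}\Big)^c,\qquad t_0\le t<T_* .
$$
Apply \eqref{apriori} on $[t_0,t]$, using $\dot B^{s_p}_{p,q}\subset\dot B^{-1}_{\infty,q}$. For $t$ near $T_*$ we obtain
$$
\sqrt{t-t_0}\,\|u(t)\|_{L^\infty}\le\exp_m\big(M(t)^{2C}\big)\le(T_*-t)^{-1/4}.
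$$
This contradicts \eqref{leray}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{typeI}]
The first inequality follows from \eqref{apriori} and \eqref{leray}. The kernel of $\Delta_j\mathbb P\,{\rm div}$ is a Schwartz function. So the equation and the $L^4$ bound of Proposition~\ref{energy} show that, for fixed $j$,
$$
\|\Delta_j(u(t)-u(t'))\|_{L^\infty}=O(|t-t'|^{1/2})\quad\text{near }T_* .
$$
Thus every block converges uniformly, and $u(T_*)$ exists. For each large $i$, \eqref{block} holds at all times close enough to $T_*$, and it involves only finitely many $j$. It therefore holds at $T_*$, which gives the second inequality. Finally, $BMO^{-1}\subset\dot B^{-1}_{\infty,\infty}$, and $\beta_j(f)\to0$ as $j\to\infty$ for $f\in VMO^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{four}}

Here the Besov norm is controlled only along a sequence of times. We follow the rescaling of \cite{Se} and the Calder\'on type splitting of \cite{Al,AB}. Because the energy class in 4D is not compact in $L^3_{loc}$, we work with a limit measure and prove nontriviality at the initial time. We use the following published results.
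\begin{itemize}
\item[(a)] If a smooth solution in 4D satisfies $r^{-3}\int_{Q(z,r)}(|u|^3+|\pi|^{3/2})\le\epsilon_0$, then $|u|\le C/r$ on $Q(z,r/4)$. This is the criterion of \cite{WW} combined with the local energy inequality; see also \cite{DG}.
\item[(b)] Let $w,\nabla w,\nabla^2w,\partial_tw$ be bounded on $\Omega\times(t_0,t_1)$, with $\Omega$ open and connected, and let $|Lw|\le C(|w|+|\nabla w|)$. Then $w\equiv0$ if either $\Omega$ is a half space and $w(t_1)=0$, or $w$ vanishes on $B\times(t_0,t_1)$ for a ball $B\subset\Omega$. These are the backward uniqueness and unique continuation theorems of \cite{ESS}.
\end{itemize}

Suppose that $\|u(t_n)\|_{\dot B^{s_p}_{p,q}}$ is bounded along a sequence $t_n\to T_*$. Constants may now depend on this bound. Put
$$
u_n(x,t)=\lambda_nu(x_n+\lambda_nx,t_n+\lambda_n^2t),\qquad\lambda_n=\sqrt{T_*-t_n},
$$
where $x_n$ will be chosen in Step 2. Each $u_n$ blows up at time $1$.

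\medskip
{\it Step 1. Splitting.} Write $f_j=\Delta_ju_n(0)$, so that $\|f_j\|_{L^p}^p\le C2^{j(p-4)}$. Let $\gamma=(p-3)/(p-2)$, and fix a small $\epsilon>0$. For any integer $J$ such that
\begin{align}\label{low}
\sum_{j\le J}\|f_j\|_{L^\infty}\le\epsilon,
\end{align}
define
$$
g_n=\sum_{j>J}\mathbb P\widetilde\Delta_j\big(f_j1_{\{|f_j|>\epsilon2^{\gamma j}\}}\big),
$$
where $\widetilde\Delta_j$ is a wider dyadic projection with $\widetilde\Delta_j\Delta_j=\Delta_j$. The sum is finite, since $u_n(0)$ is bounded. Chebyshev's inequality gives $\|g_n\|_{L^2}\le C_\epsilon2^{-J/2}$. Summing the remaining blocks gives $\|e^{t\Delta}(u_n(0)-g_n)\|_{L^\infty}\le C\epsilon t^{-\gamma/2}$ for $t\le1$.

As $\gamma<1$, Picard iteration yields a mild solution $V_n$ on $[0,1]$ with data $u_n(0)-g_n$ and $\|V_n(t)\|_{L^\infty}\le t^{-\gamma/2}$. Its derivatives and its pressure gradient are bounded uniformly in $n$ away from $t=0$. The difference $U_n=u_n-V_n$ solves a linear equation with smooth bounded coefficients on each $[0,t]$, $t<1$, and has data $g_n\in H^\infty$. So it stays in $H^\infty$ on $[0,1)$. Since $V_n$ is bounded in $L^2_tL^\infty_x$, the energy estimate gives
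\begin{align}\label{Uenergy}
\sup_{t<1}\|U_n(t)\|_{L^2}^2+\int_0^1\|\nabla U_n\|_{L^2}^2dt\le C2^{-J}.
\end{align}

{\it Step 2. A nonzero limit.} For $t\ge1/4$ and $k=1,3$, the embedding $\dot H^1(\R^4)\subset L^4$ gives
$$
\frac d{dt}\|U_n\|_{H^k}^2+\|\nabla U_n\|_{H^k}^2\le C\|U_n\|_{H^1}\|\nabla U_n\|_{H^k}^2+C\|U_n\|_{H^k}^2 .
$$
If \eqref{low} held for a sufficiently large $J$, then \eqref{Uenergy} would make $\|U_n\|_{H^1}$ small at some time in $(1/4,1/2)$. The case $k=1$ would keep it small, and the case $k=3$ would bound $U_n$ in $L^\infty$ up to time $1$. This contradicts blowup. So \eqref{low} fails for some $J=J_1$ independent of $n$.

Since $\|f_j\|_{L^\infty}\le C2^j$, we can pass to a subsequence and choose $j_0$ and $x_n$ so that $|\Delta_{j_0}u_n(0,0)|\ge c$. The same bound shows that \eqref{low} holds for some $J=J_0$ independent of $n$. We use this $J_0$ from now on.

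For each Schwartz function $\phi$ we have $|\langle\partial_tu_n,\phi\rangle|\le C_\phi t^{-\gamma}$. By \eqref{Uenergy} and the Aubin-Lions lemma, a subsequence converges in $L^2_{loc}$ to a weak solution $v$ with $\nabla v\in L^2_{loc}$. The limit is weakly continuous on $[0,1]$, and $u_n(t)\to v(t)$ as distributions for each $t\in[0,1]$. In particular $\Delta_{j_0}v(0)\ne0$. On the other hand, $u(T_*)$ is the weak limit of $u(t_n)$, so it lies in $\dot B^{-1}_{\infty,q}$. The second bound in \eqref{moll} then shows that $v(1)=0$.

{\it Step 3. The limit is irrotational.} Fix $0<t_0<1/2$. On $\R^4\times(t_0,1)$, the pressure of $u_n$ is that of $V_n$ plus
$$
\pi_n'+\pi_n''=\mathcal R_i\mathcal R_j(U_n^iU_n^j)+2\mathcal R_i\mathcal R_j(U_n^iV_n^j).
$$
By \eqref{Uenergy}, the densities $|U_n|^3+|\pi_n'|^{3/2}+|\pi_n''|^3$ are bounded in $L^1(\R^4\times(t_0,1))$. Let the finite measure $\mathfrak m$ be a weak limit of them. For small $r$, the contribution of $V_n$ in (a) is small, after a function of time is subtracted from its pressure. Hence, for a fixed $\epsilon_1>0$, all small $r$ and $2t_0\le t<1$,
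\begin{align}\label{meas}
\mathfrak m\big(\overline{Q(z,r)}\big)\le\epsilon_1r^3\quad\Longrightarrow\quad|v|\le C/r\text{ on }Q(z,r/4).
\end{align}
As $\mathfrak m$ is finite, $v$ is bounded for large $|x|$. By \eqref{serrin}, \eqref{vort} and (b), its vorticity vanishes on $\{x\cdot\mathbf e_1>R\}\times(2t_0,1)$ for some $R$.

Let $\Sigma$ be the set of points of $\R^4\times(2t_0,1)$ near which $v$ is unbounded. Apply \eqref{meas} with top time $t+r^2/32$. On a compact subset of $\Sigma$, this gives $\mathfrak m(\cC(z,r,r^2))>\epsilon_1r^3$ for all small $r$. Such a subset is therefore covered by $O(r^{-3})$ cylinders $\cC(z,3r,9r^2)$. Its projection along $\mathbf e_1$ has measure $O(r^{-3}r^5)$ for all small $r$, and so has measure zero.

Thus almost every line in space-time parallel to $\mathbf e_1$ misses $\Sigma$. By \eqref{serrin} and (b), applied in thin tubes around its compact segments, the vorticity vanishes on each such line. Since $t_0$ is arbitrary, $v$ is irrotational on $\R^4\times(0,1)$. By weak continuity, $v(0)$ is irrotational and divergence free, hence harmonic. This contradicts $\Delta_{j_0}v(0)\ne0$ and proves Theorem~\ref{four}.\qed

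\section{Leray-Hopf solutions in the endpoint space}\label{weak}

By a Leray-Hopf solution we mean a weak solution in $L^\infty(0,T;L^2)\cap L^2(0,T;\dot H^1)$ that is weakly continuous in $L^2$ and satisfies the energy inequality.

\begin{proof}[Proof of Corollary~\ref{LH}]
Inequalities \eqref{BS} and \eqref{L4} hold for divergence free $H^1$ fields with the Besov bound. Letting $r\to\infty$ in \eqref{L4} gives $u\in L^4(\R^d\times(0,T))$. Hence $\pi\in L^2_{t,x}$ and $\partial_tu\in L^2_tH^{-1}_x$. It follows that $u\in C([0,T];L^2)$, that the Besov bound holds at every time, and that $u$ satisfies \eqref{duh} and the local and global energy identities. The proofs of Propositions~\ref{energy} and \ref{epsreg} use only these facts. So both apply to $u$ with some $M$, the second at almost every $z_0$.

Fix $t_0\in(0,T)$ and a small $\epsilon>0$. Since $q<\infty$, \eqref{moll} shows that $G(t,\ell)=\ell\|\eta_\ell*u(t)\|_{L^\infty}$ is bounded and tends to zero as $\ell\to0$, for each $t$. Divide $(t_0/2,t_0)$ into $n$ intervals of length $r^2=t_0/(2n)$. By dominated convergence, for large $n$ the mean of $G(\cdot,\epsilon r)$ over one of them, say $(t_1-r^2,t_1)$, is at most $\epsilon^2$. By \eqref{BS} and Proposition~\ref{energy},
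$$
r^{-d-1}\int_{Q((x,t_1),r)}|u|\le C\epsilon+CM^4\epsilon\qquad\text{for all }x\in\R^d .
$$
For small $\epsilon$, Proposition~\ref{epsreg} with radius $r/2$ shows that $u$ is bounded on $\R^d\times(t_1-r^2/4,t_1)$.

Thus $u(t_2)\in L^2\cap L^\infty$ for some $t_2<t_0$. The bounded mild solution with this data has finite energy. By classical weak-strong uniqueness, it agrees with $u$ as long as both exist. By Theorem~\ref{main}, it cannot blow up at or before time $T$. So $u$ is smooth on $\R^d\times[t_0,T]$, and $t_0$ was arbitrary.
\end{proof}

\end{document}
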